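# A subnormal operator without nontrivial hyperinvariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the hyperinvariant subspace problem for subnormal operators, and hence for hyponormal operators, in the negative. For every bounded domain $\Omega\subset\mathbb C$ and every $1\le t\le 2$, we construct a closed $z$-invariant subspace of $L^t(\Omega,dA)$ on which multiplication by $z$ has spectrum $\overline\Omega$ and a transitive commutant. The range of exponents is sharp.

## 1. Introduction

Operators are bounded, subspaces are closed, and a subspace is *nontrivial* if it is neither $\{0\}$ nor the whole space. A set of operators is *transitive* if its members have no common nontrivial invariant subspace. A subspace is *hyperinvariant* for $S$ if it is invariant under every operator commuting with $S$. A Hilbert space operator is *subnormal* if it is the restriction of a normal operator to an invariant subspace.

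By Fuglede's theorem, every nonscalar normal operator has a nontrivial hyperinvariant subspace. A long-standing problem asks:

> Does every nonscalar subnormal operator have a nontrivial hyperinvariant subspace?

### Previous results

Brown [3] proved that subnormal operators have nontrivial invariant subspaces, and Olin and Thomson [9] proved that they are reflexive. The hyperinvariant subspace problem has a positive answer in the following cases.

* Thomson [11], building on work of Brennan [2], settled the rationally cyclic case, that is, multiplication by $z$ on the closure $R^2(K,\mu)$ of the rational functions in $L^2(\mu)$. Here the commutant is now known in detail. Extending Thomson's structure theorem [12], Yang [13] (see also Conway and Yang [5]) identified the commutant of a pure multiplication operator on $R^t(K,\mu)$ with a function algebra $H^\infty(\mathcal R)$.
* Foias, Jung, Ko and Pearcy [6] treated suitably normalized subnormal operators for which $(S^{*n}S^n)^{1/n}\not\to I$ or $(S^nS^{*n})^{1/n}\not\to0$ strongly.
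* Gamal' [7] treated subnormal contractions with $S^n\not\to0$ strongly. Her paper, from April 2026, records the general problem as open.

For general Hilbert space operators, the hyperinvariant subspace problem was recently answered negatively by OpenAI [10]; see also Müller and Tomilov [8]. Counterexamples to the invariant subspace problem followed [4, 1]. None of these operators is subnormal. Those of [10, 8] are nonzero and quasinilpotent, and those of [4, 1] are excluded by Brown's theorem.

### New results

Let $dA$ denote area measure.

**Theorem A.** *Let $\Omega\subset\mathbb C$ be a nonempty, bounded, connected open set, and let $1\le t\le2$. There is a nonzero subspace $\mathcal H\subset L^t(\Omega,dA)$, invariant under multiplication by $H^\infty(\Omega)$, such that the operator*
$$S:\mathcal H\to\mathcal H,\qquad Sf=zf,$$
*has spectrum $\overline\Omega$ and has no nontrivial hyperinvariant subspace. In fact, the algebra of operators on $\mathcal H$ that commute with all multiplications by $H^\infty(\Omega)$ is transitive.*

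For $t=2$ this solves the problem, with a normal extension of multiplicity one. Operators commuting with a subnormal operator need not lift to its normal extension, but the next theorem shows that the failure of lifting is not the cause.

**Theorem B.** *There is a nonscalar subnormal operator $S$ on a separable Hilbert space $H$, with minimal normal extension $N$, such that $\{T|_H:\ TN=NT,\ TH\subset H\}$ is transitive.*

Hilbert space lies exactly at the boundary of the phenomenon.

**Theorem C.** *For $1\le t<\infty$ the following are equivalent.*

1. *For every compactly supported finite positive measure $\mu$ on $\mathbb C$ and every $z$-invariant subspace $\mathcal H\subset L^t(\mu)$, multiplication by $z$ on $\mathcal H$ is scalar or has a nontrivial hyperinvariant subspace.*
2. *$t>2$.*

The implication (2)$\Rightarrow$(1) is essentially Brennan's classical argument [2], which we include in Section 7. The converse is new and follows from Theorem A.

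### Method

We take the following scheme from [10]: form a direct integral over the dyadic odometer, and use the diagonal operators together with intertwiners between neighbouring fibres. In [10, 8] the fibres are quasinilpotent weighted shifts whose invariant subspaces form a chain indexed by the integers. This is not available for subnormal operators. Instead, we construct fibres $H_x$ such that *every* nonzero vector of $H_{x+1}$ can be sent, by intertwiners, arbitrarily close to the constant function $1\in H_x$.

The fibres are built from norms of the form $\|g\|+M\|\bar\partial g\|$. Two facts make this work. For every $M$, points have zero capacity when $t\le2$, so one can approximately divide by any nonzero holomorphic function. When $M$ is very large, bounded sets are close to normal families, so finitely many multipliers suffice for this division. We iterate, adjoining at each level a new variable that plays the role of $\bar z$. Passing from $x+1$ to $x$ lowers $M$ sharply at all but finitely many levels, and this suppresses the errors. The choice of rapidly growing parameters by compactness is in the spirit of the constructions of Enflo and Read.

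The proofs use only standard analysis and do not rely on the results cited above.

### Conventions for Sections 2–6

Fix $1\le t\le2$. After a change of variable $z\mapsto az+b$, we may assume that $\Omega\subset[0,1)^2$. Put
$$r(z)=\operatorname{dist}(z,\mathbb C\setminus\Omega),\qquad d\nu=r^2\,dA .$$
We write $\|\cdot\|$ for the norm of $L^t(\nu)$ and $\|\cdot\|_\infty$ for the supremum over $\Omega$. Note that $\nu(\Omega)\le1$, that $|z|\le2$ on $\Omega$, and that $\nu$ is comparable to area on compact subsets of $\Omega$. The operator $\bar\partial=\partial/\partial\bar z$ is taken in the sense of distributions. Its fundamental solution is $1/(\pi z)$. The area of a set $E$ is $|E|$.

## 2. Approximate division

**Lemma 2.1.** *Let $Z\subset\Omega$ have no accumulation point in $\Omega$, and let $\varepsilon>0$. There is $\psi\in C_c^\infty(\Omega\setminus Z)$ with $\|\psi-1\|+\|\bar\partial\psi\|<\varepsilon$.*

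*Proof.* Since $\nu(\Omega)\le1$ and $t\le2$, it suffices to treat $t=2$. For $a>0$ let $\phi_a=\min\{1,(r/a-1)_+\}$. This is a Lipschitz function with compact support in $\Omega$. As $a\to0$, we have $\phi_a\to1$ pointwise and boundedly on $\Omega$, and
$$\int|\nabla\phi_a|^2\,d\nu\le4\,\bigl|\{z\in\Omega: r(z)\le2a\}\bigr|\longrightarrow0 .$$
Fix $a$ with $\|\phi_a-1\|+\|\bar\partial\phi_a\|<\varepsilon$. The support of $\phi_a$ contains only finitely many points $z_1,\dots,z_q$ of $Z$.

For $0<b<1$ let
$$\ell_b(z)=\min\Bigl\{1,\Bigl(2-\frac{\log|z|}{\log b}\Bigr)_+\Bigr\}.$$
Then $\ell_b=0$ for $|z|\le b^2$, $\ell_b=1$ for $|z|\ge b$, and $\int|\nabla\ell_b|^2dA=2\pi/|\log b|$. Hence, for small $b$, the Lipschitz function $\phi_a\prod_i\ell_b(z-z_i)$ satisfies the required inequality. It has compact support in $\Omega\setminus Z$, and mollifying it gives $\psi$. ∎

**Lemma 2.2.** *Let $K\subset\Omega$ be compact, and let $C,M\ge1$ and $\varepsilon>0$. There are $\delta>0$ and a finite set $\mathcal P\subset\mathbb C[z,\bar z]$ with the following property. If $g,\bar\partial g\in L^t(\nu)$ and*
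$$\|g\|\le C,\qquad\|1_Kg\|\ge1,\qquad\|\bar\partial g\|\le\delta,$$
*then some $p\in\mathcal P$ satisfies*
$$\|pg-1\|+M\|g\,\bar\partial p\|<\varepsilon. \tag{2.1}$$

*Proof.* Enumerate the polynomials in $z,\bar z$ with coefficients in $\mathbb Q+i\mathbb Q$ as $p_1,p_2,\dots$. If the lemma fails, then for each $m$ there is $g_m$ with
$$\|g_m\|\le C,\qquad \|1_Kg_m\|\ge1,\qquad \|\bar\partial g_m\|\le1/m,$$
for which (2.1) fails for all of $p_1,\dots,p_m$.

Let $U$ be open and relatively compact in $\Omega$. By Young's inequality, $v_m=\frac1{\pi z}*(1_U\bar\partial g_m)$ tends to $0$ in $L^t(U,dA)$. The functions $g_m-v_m$ are holomorphic in $U$ by Weyl's lemma, and they are bounded in $L^t(U,dA)$. By Montel's theorem and a diagonal argument, a subsequence of $(g_m)$ converges in $L^t_{\rm loc}(\Omega)$ to a holomorphic function $h$.

We have $\|1_Kh\|\ge1$. Since $\Omega$ is connected, the zero set $Z$ of $h$ has no accumulation point in $\Omega$. By Lemma 2.1, choose $\psi\in C_c^\infty(\Omega\setminus Z)$ with $\|\psi-1\|+M\|\bar\partial\psi\|<\varepsilon/2$. Put $\chi=\psi/h\in C_c^\infty(\Omega)$. Then $\chi h=\psi$ and $h\bar\partial\chi=\bar\partial\psi$. Thus, for all large $m$ in the subsequence,
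$$\|\chi g_m-1\|+M\|g_m\bar\partial\chi\|<\varepsilon/2 .$$
Polynomials are dense in $C^1([0,1]^2)$, so some $p_j$ satisfies
$$C\bigl(\|p_j-\chi\|_\infty+M\|\bar\partial p_j-\bar\partial\chi\|_\infty\bigr)<\varepsilon/2 .$$
Then (2.1) holds for $p_j$ and $g_m$ for arbitrarily large $m$, a contradiction. ∎

## 3. The fibres

### Polynomials and their Taylor coefficients

Let $I$ be the countable set of finitely supported sequences $\alpha=(\alpha_1,\alpha_2,\dots)$ of nonnegative integers. We use standard multi-index notation, with $e_j$ the $j$-th unit sequence. Let $I_{<n}$ and $I_{\ge n}$ consist of the multi-indices supported in $\{1,\dots,n-1\}$ and $\{n,n+1,\dots\}$, respectively.

Let $\mathcal O=H^\infty(\Omega)[w_1,w_2,\dots]$ be the ring of polynomials in the variables $w_j$ whose coefficients are bounded holomorphic functions of $z\in\Omega$. Expand $F\in\mathcal O$ about the point $w_1=w_2=\dots=\bar z$:
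$$F(z,w)=\sum_{\alpha\in I}F_\alpha(z)\prod_j(w_j-\bar z)^{\alpha_j}. \tag{3.1}$$
The sum is finite, and each $F_\alpha$ is bounded and smooth on $\Omega$. **We identify $F$ with the family $(F_\alpha)_{\alpha\in I}$.** In particular, the polynomial $1$ is the family with entry $1$ at $\alpha=0$ and all other entries zero.

The left side of (3.1) is holomorphic in $z$. Applying $\bar\partial$ and comparing coefficients gives
$$\bar\partial F_\alpha=\sum_j(\alpha_j+1)F_{\alpha+e_j}. \tag{3.2}$$

For $G\in\mathcal O$ and any family $u=(u_\alpha)$ of functions on $\Omega$, define
$$(Gu)_\alpha=\sum_{\beta\le\alpha}G_\beta u_{\alpha-\beta}.$$
This extends the multiplication of $\mathcal O$. For $\varphi\in H^\infty(\Omega)$ it gives $(\varphi u)_\alpha=\varphi u_\alpha$.

For $p\in\mathbb C[z,\bar z]$, let $p^{(n)}\in\mathcal O$ be obtained by replacing $\bar z$ with $w_n$. Its entry at $ie_n$ is $\bar\partial^ip/i!$ for $i\ge0$, and its other entries vanish. Put
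$$\|p\|_*=\sum_{i\ge0}\|\bar\partial^ip\|_\infty/i!\,.$$

### Norms

The *parameters of level $n\ge1$* are numbers
$$M_{n,k}\ge2^n\quad(0\le k<2^n),\qquad 0<\eta_n\le1,\qquad D_n\in\{1,2,\dots\}.$$
They are arbitrary in this section and will be chosen in Section 4. Put
$$d_{n,k}=(2^n-k)D_n,\qquad
\omega_{n,k}(i)=\begin{cases}1,&i=0,\\ M_{n,k},&i=1,\\ \eta_nM_{n,k},&i\ge2.\end{cases}$$

Let $X$ be the compact group of $2$-adic integers, with Haar probability measure $dx$. For $x\in X$, let $x_n\in\{0,\dots,2^n-1\}$ be the residue of $x$ modulo $2^n$. Define
$$W_x(\alpha)=\prod_n\omega_{n,x_n}(\alpha_n).$$
For fixed $\alpha$, this is a positive, locally constant function of $x$.

Let $\mathcal L_x$ be the Banach space of families $u=(u_\alpha)_{\alpha\in I}$ in $L^t(\nu)$ with
$$\|u\|_x=\Bigl(\sum_\alpha W_x(\alpha)^t\|u_\alpha\|^t\Bigr)^{1/t}<\infty .$$
Finally, let
$$\mathcal O_x=\{F\in\mathcal O:\ \deg_{w_n}F\le d_{n,x_n}\text{ for all }n\},\qquad H_x=\text{the closure of }\mathcal O_x\text{ in }\mathcal L_x .$$

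**Lemma 3.1.** *Identity (3.2) holds for every $u\in H_x$, and the series converges absolutely in $L^t(\nu)$. Moreover,*
$$W_x(\alpha)\|\bar\partial u_\alpha\|\le c_\alpha\|u\|_x,$$
*where $c_\alpha$ does not depend on $x$ or $u$.*

*Proof.* The ratio $W_x(\alpha)/W_x(\alpha+e_j)$ is at most $2^{-j}$ if $\alpha_j=0$, and at most $1/\eta_j$ otherwise. So for $u\in\mathcal L_x$,
$$W_x(\alpha)\sum_j(\alpha_j+1)\|u_{\alpha+e_j}\|\le\Bigl(1+\sum_{j:\,\alpha_j>0}\frac{\alpha_j+1}{\eta_j}\Bigr)\|u\|_x .$$
Hence (3.2) passes from $\mathcal O_x$ to its closure, in the sense of distributions, and the estimate follows. ∎

**Lemma 3.2.** *Multiplication by a fixed $G\in\mathcal O$ is bounded on $\mathcal L_x$, uniformly in $x$. For $p\in\mathbb C[z,\bar z]$,*
$$\|p^{(n)}u\|_x\le M_{n,x_n}\|p\|_*\|u\|_x. \tag{3.3}$$

*Proof.* We have $\omega_{n,k}(i')\le M_{n,k}\,\omega_{n,k}(i)$ whenever $i'\ge i$. Therefore $W_x(\alpha+\beta)\le W_x(\alpha)\prod_{n:\,\beta_n>0}M_{n,x_n}$. By the triangle inequality, multiplication by $G$ has norm at most $\sum_\beta\|G_\beta\|_\infty\prod_{n:\,\beta_n>0}M_{n,x_n}$. Both claims follow. ∎

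### Removing the first variables

Let $J_n$ be the finite set of $\beta\in I_{<n}$ with $\beta_j\le d_{j,0}$ for all $j<n$. For $\beta\in J_n$ and a family $u$, define a family $\pi_{n,\beta}u$ by
$$(\pi_{n,\beta}u)_\gamma=\sum_{\alpha\in J_n,\ \alpha\ge\beta}\binom\alpha\beta(-\bar z)^{|\alpha-\beta|}u_{\alpha+\gamma}\qquad(\gamma\in I_{\ge n}), \tag{3.4}$$
and $(\pi_{n,\beta}u)_\gamma=0$ for $\gamma\notin I_{\ge n}$.

For $F\in\mathcal O_x$, expand the factors with $j<n$ in (3.1) by the binomial theorem. This shows that $\pi_{n,\beta}F$ is the coefficient of $w^\beta$ when $F$ is regarded as a polynomial in $w_1,\dots,w_{n-1}$. Thus
$$F\in\mathcal O_x\ \Longrightarrow\ \pi_{n,\beta}F\in\mathcal O_x\cap H^\infty(\Omega)[w_n,w_{n+1},\dots]. \tag{3.5}$$

**Lemma 3.3.** *There is $B_n\ge1$, depending only on the parameters of levels less than $n$, such that for all $x\in X$, all $u\in\mathcal L_x$ and all compact $K\subset\Omega$,*
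$$\|\pi_{n,\beta}u\|_x\le B_n\|u\|_x\qquad(\beta\in J_n), \tag{3.6}$$
$$\|1_Ku_\alpha\|\le B_n\max_{\beta\in J_n}\|1_K(\pi_{n,\beta}u)_0\|\qquad(\alpha\in J_n). \tag{3.7}$$

*Proof.* Take
$$B_n=\Bigl(\max_{x\in X,\ \alpha\in J_n}W_x(\alpha)^{-1}\Bigr)\sum_{\alpha,\beta\in J_n,\ \alpha\ge\beta}\binom\alpha\beta2^{|\alpha-\beta|}.$$
This involves only levels less than $n$, and both factors are at least $1$.

For $\alpha\in J_n$ and $\gamma\in I_{\ge n}$ we have $W_x(\alpha+\gamma)=W_x(\alpha)W_x(\gamma)$. So the map $u\mapsto(u_{\alpha+\gamma})_{\gamma\in I_{\ge n}}$ has norm at most $W_x(\alpha)^{-1}$ on $\mathcal L_x$. This gives (3.6).

Binomial inversion of (3.4) with $\gamma=0$ gives
$$u_\alpha=\sum_{\beta\in J_n,\ \beta\ge\alpha}\binom\beta\alpha\bar z^{|\beta-\alpha|}(\pi_{n,\beta}u)_0\qquad(\alpha\in J_n),$$
and (3.7) follows. ∎

## 4. The parameters and the main estimate

Let $K_n=\{z: r(z)\ge1/n\}$. These compact sets increase to $\Omega$. Order the pairs $(n,k)$, with $n\ge1$ and $0\le k<2^n$, lexicographically. Start with $M_{1,0}=2$.

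Suppose that $M_{n,0}$ and all parameters of levels less than $n$ have been chosen. Then $B_n$ is determined. Put
$$C_n=nB_n^2.$$
For $k=0,1,\dots,2^n-1$ in turn, do the following.

1. Apply Lemma 2.2 with $(K,C,M,\varepsilon)=(K_n,C_n,M_{n,k},1/n)$. This gives $\delta_{n,k}>0$ and a finite set $\mathcal P_{n,k}$.
2. Choose $R_{n,k}\ge2$, at least as large as every previously chosen $R$, such that
$$R_{n,k}\ge\frac{2C_n}{\delta_{n,k}},\qquad R_{n,k}\ge n\,C_nM_{n,k}\|p\|_*\quad\text{for all }p\in\mathcal P_{n,k}. \tag{4.1}$$
3. Define the next $M$ to be $R_{n,k}M_{n,k}$. This is $M_{n,k+1}$ if $k<2^n-1$, and $M_{n+1,0}$ if $k=2^n-1$.

To finish level $n$, put $\eta_n=1/R_{n,2^n-1}$. Choose $D_n\ge1$ at least as large as the degree in $\bar z$ of every polynomial in $\bigcup_k\mathcal P_{n,k}$.

Each $M$ is at least twice its predecessor, so $M_{n,k}\ge2^n$, as required. Also $\eta_n\le1/R_{n,k}$ for all $k$.

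**Proposition 4.1.**

(a) *Suppose that $x_n=k\le2^n-2$, and let $\beta\in J_n$ and $p\in\mathcal P_{n,k}$. Then $p^{(n)}\pi_{n,\beta}$ maps $\mathcal L_{x+1}$ into $\mathcal L_x$ with norm at most $M_{n,k}\|p\|_*B_n$, and it maps $\mathcal O_{x+1}$ into $\mathcal O_x$.*

(b) *Let $x\ne-1$, and let $u\in H_{x+1}$ with $\|u\|_{x+1}=1$. For all sufficiently large $n$ we have $x_n\le2^n-2$, and there are $\beta\in J_n$ and $p\in\mathcal P_{n,x_n}$ such that*
$$\bigl\|\,nB_n\,p^{(n)}\pi_{n,\beta}u-1\,\bigr\|_x\le\frac3n .$$

*Proof.* Suppose that $x_n=k\le2^n-2$, and write $M=M_{n,k}$ and $R=R_{n,k}$. For every $j\ge n$ we have $x_j\ne2^j-1$. Consequently
$$(x+1)_j=x_j+1,\qquad M_{j,x_j+1}=R_{j,x_j}M_{j,x_j}\ge R\,M_{j,x_j}\qquad(j\ge n).$$
It follows that $W_x(\gamma)\le W_{x+1}(\gamma)/R$ for every nonzero $\gamma\in I_{\ge n}$. Thus, for a family $v$ supported on $I_{\ge n}$,
$$\|v\|_x\le\|v\|_{x+1},\qquad\text{and}\qquad\|v\|_x\le R^{-1}\|v\|_{x+1}\ \text{ if }v_0=0. \tag{4.2}$$

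(a) The norm bound follows from (3.6), (4.2) and (3.3). Let $F\in\mathcal O_{x+1}$. By (3.5), $p^{(n)}\pi_{n,\beta}F$ is an element of $\mathcal O$ that does not involve $w_1,\dots,w_{n-1}$. Its degree in $w_n$ is at most $d_{n,k+1}+D_n=d_{n,k}$. For $j>n$, its degree in $w_j$ is at most $d_{j,x_j+1}\le d_{j,x_j}$. So it belongs to $\mathcal O_x$.

(b) Choose $\alpha$ with $u_\alpha\ne0$. Since $u\in H_{x+1}$, we have $\alpha_j\le d_{j,0}$ for all $j$. Therefore, for all large $n$,
$$x_n\le2^n-2,\qquad\alpha\in J_n,\qquad\|1_{K_n}u_\alpha\|\ge1/n .$$
Fix such an $n$, and let $k,M,R$ be as above. By Lemma 3.3 there is $\beta\in J_n$ such that $v=nB_n\pi_{n,\beta}u$ and its entry $g=v_0$ satisfy
$$\|g\|\le\|v\|_{x+1}\le C_n,\qquad\|1_{K_n}g\|\ge1 .$$
The family $v$ is supported on $I_{\ge n}$. It lies in $H_{x+1}$ by (3.5) and (3.6). By Lemma 3.1, the doubling of the $M$'s, and (4.1),
$$\|\bar\partial g\|\le\sum_{j\ge n}\|v_{e_j}\|\le C_n\sum_{j\ge n}\frac1{M_{j,x_j+1}}\le\frac{2C_n}{M_{n,k+1}}\le\frac{2C_n}R\le\delta_{n,k}.$$
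By the choice of $\mathcal P_{n,k}$, some $p\in\mathcal P_{n,k}$ satisfies
$$\|pg-1\|+M\|g\,\bar\partial p\|<1/n .$$

Write $v=v'+v''$ in $\mathcal L_x$, where $v'$ has entry $g$ at the index $0$ and zeros elsewhere. Then $v''_0=0$, so (3.3), (4.2) and (4.1) give
$$\|p^{(n)}v''\|_x\le M\|p\|_*\,\frac{C_n}R\le\frac1n .$$
The family $p^{(n)}v'$ has entry $g\,\bar\partial^ip/i!$ at $ie_n$ and zeros elsewhere. Since $\eta_n\le1/R$, (4.1) gives
$$\|p^{(n)}v'-1\|_x\le\|pg-1\|+M\|g\,\bar\partial p\|+\eta_nM\sum_{i\ge2}\frac{\|g\,\bar\partial^ip\|}{i!}\le\frac1n+\frac{M\|p\|_*C_n}R\le\frac2n .$$
Adding the last two estimates proves (b). ∎

## 5. The direct integral

Let $\mathcal L$ be the $L^t$ space of $X\times I\times\Omega$ for the $\sigma$-finite measure $W_x(\alpha)^t\,dx\,d\alpha\,d\nu(z)$, where $d\alpha$ is counting measure. This space is separable. We regard its elements as measurable fields $x\mapsto f(x)\in\mathcal L_x$, so that
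$$\|f\|_{\mathcal L}^t=\int_X\|f(x)\|_x^t\,dx .$$

Call a field *elementary* if it is a finite sum of fields $x\mapsto1_Y(x)F$, where $Y\subset X$ is Borel and $F\in\mathcal O$ belongs to $\mathcal O_x$ for every $x\in Y$. Let $H$ be the closure of the elementary fields in $\mathcal L$. It is invariant under multiplication by $H^\infty(\Omega)$, and it contains the constant field $\mathbf 1$ with value $1\in\mathcal O$. Passing to almost everywhere convergent subsequences shows that every $f\in H$ satisfies $f(x)\in H_x$ for almost every $x$.

Let $\mathcal T$ be the set of operators on $\mathcal L$ of the following three types.

**(i)** $f\mapsto1_Yf$, where $Y\subset X$ is Borel.

**(ii)** For $n\ge1$, $0\le k\le2^n-2$, $\beta\in J_n$ and $p\in\mathcal P_{n,k}$, the operator
$$(Af)(x)=\begin{cases}p^{(n)}\pi_{n,\beta}\,f(x+1),&x_n=k,\\0,&x_n\ne k.\end{cases}$$

**(iii)** $f\mapsto\bigl(x\mapsto1_Y(x)\,F\,\pi_{n,0}f(x)\bigr)$, where $Y$ is Borel, $F\in\mathcal O$ involves only $w_1,\dots,w_{n-1}$, and $F\in\mathcal O_x$ for all $x\in Y$.

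Operators of type (ii) are bounded and preserve elementary fields, by Proposition 4.1(a) and the translation invariance of $dx$. Operators of type (iii) are bounded by Lemmas 3.2 and 3.3. They preserve elementary fields by (3.5), since the two factors involve disjoint sets of variables. Hence every member of $\mathcal T$ leaves $H$ invariant. All these operators act pointwise in $z$, so they commute on $\mathcal L$ with multiplication by $H^\infty(\Omega)$.

**Theorem 5.1.** *The restrictions to $H$ of the operators in $\mathcal T$ form a transitive set. Multiplication by $z$ on $H$ has spectrum $\overline\Omega$.*

*Proof.* Let $\mathcal M\subset H$ be a nonzero subspace invariant under $\mathcal T$.

*Step 1. If $f\in\mathcal M$ and $Y=\{x:f(x)\ne0\}$, then $1_{Y-1}\mathbf 1\in\mathcal M$.*

Enumerate the positive rational multiples of the operators of type (ii) as $A_1,A_2,\dots$. Let $\varepsilon>0$. For almost every $x\in Y-1$, we have $x\neq-1$ and $f(x+1)$ is a nonzero element of $H_{x+1}$. By Proposition 4.1(b), there is then an index $l$ with
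$$\|(A_lf)(x)-1\|_x<\varepsilon .$$
Let $Y_l$ be the measurable set of $x\in Y-1$ for which $l$ is the least such index. These sets partition $Y-1$ up to a null set.

The terms of the series $\sum_l1_{Y_l}A_lf$ belong to $\mathcal M$, have disjoint supports in $X$, and have fibre norms at most $1+\varepsilon$. So the series converges in $\mathcal M$, and its sum is within $\varepsilon$ of $1_{Y-1}\mathbf 1$. Since $\mathcal M$ is closed, the claim follows.

*Step 2. $\mathbf 1\in\mathcal M$.*

Start with a nonzero $f\in\mathcal M$, so that $Y$ has positive measure. Iterating Step 1 gives $1_{Y-m}\mathbf 1\in\mathcal M$ for all $m\ge1$. The set $Y^*=\bigcup_{m\ge1}(Y-m)$ has positive measure and satisfies $Y^*-1\subset Y^*$. Translation by $1$ preserves measure and is ergodic, since $\mathbb Z$ is dense in $X$. So $Y^*$ has full measure. Using operators of type (i) to make the sets $Y-m$ disjoint, and then summing, we obtain $\mathbf 1\in\mathcal M$.

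*Step 3. $\mathcal M=H$.*

Since $\pi_{n,0}1=1$, an operator of type (iii) sends $\mathbf 1$ to $1_YF$. Every $F\in\mathcal O$ involves only finitely many variables. Hence $\mathcal M$ contains all elementary fields, and $\mathcal M=H$.

*The spectrum.* If $\lambda\notin\overline\Omega$, then $(z-\lambda)^{-1}\in H^\infty(\Omega)$, so $\lambda$ is not in the spectrum. Let $\lambda\in\Omega$. If multiplication by $z-\lambda$ were invertible on $H$, there would be $f\in H$ with $(z-\lambda)^2f=\mathbf 1$. Then $f(x)_0=(z-\lambda)^{-2}$ for almost every $x$, but this function is not in $L^t(\nu)$. So the spectrum contains $\Omega$, and it equals $\overline\Omega$. ∎

**Proof of Theorem B.** Take $t=2$. Multiplication by $z$ on $\mathcal L$ is a normal operator $N_0$, so $S=N_0|_H$ is subnormal. It is nonscalar because its spectrum is $\overline\Omega$. Its minimal normal extension $N$ is the restriction of $N_0$ to the closed span of $\bigcup_{m\ge0}N_0^{*m}H$. Each operator in $\mathcal T$ preserves $H$ and commutes with $N_0$ and $N_0^*$. It therefore preserves this span, and its restriction commutes with $N$. Now apply Theorem 5.1. ∎

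## 6. Passing to scalar functions

To prove Theorem A, we embed $H$ isomorphically into $L^t(\Omega,dA)$ in a way that respects multiplication by $H^\infty(\Omega)$. We do this by encoding $x$ and $\alpha$ in a sparse set of binary digits of $z$.

Let $Q_0=[0,1)^2$. In this section, $\|\cdot\|_{L^t}$ denotes the norm of $L^t(Q_0,dA)$ or of $L^t(X\times Q_0,dx\,dA)$, as appropriate. The letter $c$ denotes absolute constants. Call $g(x,z)$ *admissible* if it is a finite sum of functions $1_Y(x)h(z)$, where $Y\subset X$ is Borel and $h$ is Lipschitz with compact support in $\Omega$.

**Lemma 6.1.** *There are pairwise disjoint Borel sets $E_N\subset Q_0$ of positive area, and measure-preserving Borel maps $\xi_N:Q_0\to X$, for $N\ge1$, such that*
$$(T_Ng)(z)=|E_N|^{-1/t}\,1_{E_N}(z)\,g(\xi_N(z),z)$$
*satisfies*
$$\bigl|\,\|T_Ng\|_{L^t}-\|g\|_{L^t}\bigr|\le c\,2^{-N/4}\|\bar\partial g\|_{L^t}$$
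*for every admissible $g$. Here $\bar\partial$ acts in the variable $z$.*

*Proof.* Under area measure on $Q_0$, the binary digits of $\operatorname{Re}z$ and $\operatorname{Im}z$ are independent fair bits. For $i\ge1$, let $a_i(z)$ and $b_i(z)$ be the digits in position $8i$ of $\operatorname{Re}z$ and $\operatorname{Im}z$, respectively. Call these digits *marked*. Put
$$\xi_N=\sum_{i\ge0}b_{N+1+i}\,2^i\in X,$$
$$G_N=\{z:\ a_i(z)=0\text{ for }N^2<i\le(N+1)^2\},\qquad E_N=G_N\setminus\bigcup_{j>N}G_j .$$
The map $\xi_N$ sends area to Haar measure. The sets $G_N$ are independent and $|G_N|=2^{-2N-1}$, so $|E_N|>0$. The sets $E_N$ are pairwise disjoint, and $E_N$ depends only on the digits $a_i$ with $i>N$.

*Step 1: dyadic step functions.* Let $u(x,z)=\sum_Qu_Q(x)1_Q(z)$, where $Q$ runs over the dyadic subsquares of $Q_0$ of side $2^{-m}$, and each $u_Q$ is bounded and Borel. Define $T_Nu$ by the same formula as $T_Ng$.

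Each $Q$ is specified by the first $m$ digits of both coordinates. Dropping the conditions on the marked digits gives a set $Q'\supset Q$ with $|Q'|\le2^{m/4}|Q|$. Now $Q'$, $E_N$ and $\xi_N$ depend on disjoint sets of digits, so they are independent. Therefore
$$\|T_Nu\|_{L^t}^t=\frac1{|E_N|}\sum_Q\int_{Q\cap E_N}|u_Q\circ\xi_N|^t\,dA\le\sum_Q|Q'|\int_X|u_Q|^t\,dx .$$
If $m=N$, then $Q$, $E_N$ and $\xi_N$ are already independent. We conclude that
$$\|T_Nu\|_{L^t}\le2^{m/4}\|u\|_{L^t},\qquad\text{and}\qquad\|T_Nu\|_{L^t}=\|u\|_{L^t}\ \text{ if }m=N. \tag{6.1}$$

*Step 2: approximation.* An admissible $g$ satisfies $g=\frac1{\pi z}*\bar\partial g$, with convolution in $z$. For $0<|h|\le2$,
$$\int_{|\zeta|\le2}\Bigl|\frac1{\zeta+h}-\frac1\zeta\Bigr|\,dA(\zeta)\le c|h|\log\frac4{|h|}\le c|h|^{1/2}.$$
Young's inequality gives
$$\|g(x,z+h)-g(x,z)\|_{L^t}\le c|h|^{1/2}\|\bar\partial g\|_{L^t}.$$
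Let $g_m$ be obtained by averaging $g$ in $z$ over the dyadic squares of side $2^{-m}$. Then
$$|g-g_m|(x,z)\le4^m\int_{|h|\le2^{1-m}}|g(x,z+h)-g(x,z)|\,dA(h),$$
so Minkowski's inequality gives
$$\|g-g_m\|_{L^t}\le c\,2^{-m/2}\|\bar\partial g\|_{L^t}. \tag{6.2}$$

Since $g_m\to g$ uniformly, (6.1) and (6.2) imply
$$\|T_Ng-T_Ng_N\|_{L^t}\le\sum_{m\ge N}2^{(m+1)/4}\|g_{m+1}-g_m\|_{L^t}\le c\,2^{-N/4}\|\bar\partial g\|_{L^t}.$$
Finally, $\|T_Ng_N\|_{L^t}=\|g_N\|_{L^t}$ by (6.1). Applying (6.2) with $m=N$ completes the proof. ∎

**Proof of Theorem A.** Let $(\phi_i)$ be a locally finite partition of unity on $\Omega$ by nonnegative functions in $C_c^\infty(\Omega)$. Put
$$\theta_i=\phi_i\,r^{2/t}\Bigl(\sum_l\phi_l^t\Bigr)^{-1/t}.$$
Each $\theta_i$ is Lipschitz with compact support in $\Omega$, and $\sum_i\theta_i^t=r^2$. For an elementary field $f$, define the admissible functions
$$(P_{\alpha,i}f)(x,z)=W_x(\alpha)\,\theta_i(z)\,f(x)_\alpha(z).$$
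Enumerate the maps $P_{\alpha,i}$ as $P_1,P_2,\dots$. Then
$$\sum_l\|P_lf\|_{L^t}^t=\|f\|_{\mathcal L}^t. \tag{6.3}$$

The function $r$ is bounded below on the support of each $\theta_i$. So the product rule and Lemma 3.1 give constants $\kappa_l$, independent of $f$, with $\|\bar\partial P_lf\|_{L^t}\le\kappa_l\|f\|_{\mathcal L}$. By Lemma 6.1 we can choose $N_1<N_2<\cdots$ such that
$$\bigl|\,\|T_{N_l}P_lf\|_{L^t}-\|P_lf\|_{L^t}\bigr|\le2^{-l-1}\|f\|_{\mathcal L} \tag{6.4}$$
for all $l$ and all elementary $f$.

Define
$$\Phi f=\sum_lT_{N_l}P_lf .$$
The summands vanish outside the disjoint sets $E_{N_l}\cap\Omega$. By (6.3), (6.4) and the triangle inequality in $\ell^t$,
$$\tfrac12\|f\|_{\mathcal L}\le\|\Phi f\|_{L^t}\le\tfrac32\|f\|_{\mathcal L}.$$
So $\Phi$ extends to an isomorphism of $H$ onto a closed subspace $\mathcal H\subset L^t(\Omega,dA)$.

The definitions give $\Phi(\varphi f)=\varphi\,\Phi f$ for all $\varphi\in H^\infty(\Omega)$. Thus $\mathcal H$ is invariant under multiplication by $H^\infty(\Omega)$, and the operators $\Phi(T|_H)\Phi^{-1}$, for $T\in\mathcal T$, commute with all these multiplications. By Theorem 5.1, they form a transitive set, and multiplication by $z$ on $\mathcal H$ has spectrum $\overline\Omega$. ∎

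## 7. Sharpness of the exponent

**Proof of Theorem C.** Theorem A, with $\mu$ equal to area measure on a disc, shows that (1) fails for $1\le t\le2$.

Let $t>2$, so that $s=t/(t-1)<2$. Suppose that multiplication by $z$ is a nonscalar operator $S$ on $\mathcal H\subset L^t(\mu)$. If $(S-\lambda)\mathcal H$ is not dense for some $\lambda$, then its closure is a nontrivial hyperinvariant subspace. So assume that all these ranges are dense.

Let $g\in L^s(\mu)$ annihilate $\mathcal H$. Since $s<2$, Fubini's theorem shows that $g/(z-\lambda)\in L^s(\mu)$ for area-almost every $\lambda$. For such $\lambda$, excluding the countably many atoms of $\mu$, the functional
$$f\longmapsto\int\frac{f(z)g(z)}{z-\lambda}\,d\mu(z)$$
is bounded on $\mathcal H$ and vanishes on $(S-\lambda)\mathcal H$. It therefore vanishes on $\mathcal H$. So for each $f\in\mathcal H$, the Cauchy transform of $fg\,\mu$ is zero almost everywhere. Applying $\bar\partial$ gives $fg=0$ $\mu$-almost everywhere. By the Hahn–Banach theorem, $1_Df\in\mathcal H$ for every $f\in\mathcal H$ and every Borel set $D$.

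Since $S$ is nonscalar, some nonzero $f\in\mathcal H$ is not an eigenvector. The support of $|f|^t\mu$ then contains at least two points. Let $D$ be a closed disc of radius $\rho>0$, centred at one of these points $\lambda$ and omitting the other. The subspace
$$\{h\in\mathcal H:\ h=0\ \ \mu\text{-a.e. off }D\}=\Bigl\{h\in\mathcal H:\ \sup_m\rho^{-m}\|(S-\lambda)^mh\|_{L^t(\mu)}<\infty\Bigr\}$$
is closed by the first description and hyperinvariant by the second. It contains $1_Df\ne0$ and does not contain $f$, so it is nontrivial. ∎

**Remark.** Our construction uses a direct integral over a nonatomic space. It does not decide whether Thomson's theorem [11] extends to subnormal operators of finite cyclic multiplicity. It also does not address the ordinary invariant subspace problem for hyponormal operators.
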